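\documentclass[11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\bN}{\bar N}
\newcommand{\bL}{\bar L}
\newcommand{\bD}{\bar D}
\newcommand{\bt}{\bar\theta}
\newcommand{\bc}{\bar\chi}
\newcommand{\Si}{\Sigma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbR}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
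\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\const}{const}

\title{Rigidity in the null Penrose inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Null geometry; MOTS; Bondi mass; Penrose inequality; Black hole uniqueness.}

\begin{document}

\begin{abstract}
The null Penrose inequality bounds the Bondi mass of a null cone from below in terms of the area of a marginally outer trapped cross-section. We prove that equality holds precisely when the cone carries the geometry of a null hypersurface in Schwarzschild spacetime which joins the horizon to null infinity. No symmetry, smallness or special foliation is assumed. The key step shows that every other cone can be deformed, within the dominant energy condition, so that its Penrose deficit decreases. We also settle the equality case of the Gibbons--Penrose inequality in Schwarzschild spacetime.
\end{abstract}

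\maketitle

\section{Introduction}

Let $\bN$ be a null cone in a spacetime $(\bar M^4,\bar g)$, which starts at a marginally outer trapped surface (MOTS) $\Si_0$ and reaches null infinity. The null Penrose conjecture, which goes back to \cite{Pen}, predicts that under the dominant energy condition the Bondi mass of $\bN$ satisfies
\begin{equation}\label{NPI}
m_B\geq\sqrt{\frac{|\Si_0|}{16\pi}},
\end{equation}
and it is expected that equality characterises the Schwarzschild geometry. We refer to \cite{BR} for a survey. Both sides of \eqref{NPI} have been studied by curvature flows within $\bN$. Roesch--Scheuer \cite{RS} used such a flow to locate the MOTS. Foliations by surfaces of constant spacetime mean curvature were constructed near a stable MOTS by Lambert--Scheuer \cite{LS}, and near infinity by Kr\"oncke--Wolff \cite{KW}.

The classical approach to \eqref{NPI} is to join the two ends of $\bN$ by a foliation along which some quasi-local mass is monotone. Following Ludvigsen--Vickers \cite{LV} and Bergqvist \cite{Be}, Mars--Soria \cite{MS2} obtained a Penrose-type bound along a foliation which need not become round. Sauter \cite{Sa} treated shear-free vacuum cones, and Alexakis \cite{Al} treated vacuum perturbations of Schwarzschild spacetime. Roesch \cite{Ro} proved \eqref{NPI} for cones with a doubly convex foliation. If the foliation is strictly doubly convex, he showed that equality forces $\bN$ to be the rotationally symmetric Schwarzschild cone.

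The Penrose inequality for spacelike initial data, proved in the time-symmetric case by Huisken--Ilmanen \cite{HI} and Bray \cite{Br}, was recently obtained in general in a preprint of OpenAI \cite{O1}. The companion papers \cite{O2,O3} treat its equality case and a class of hyperboloidal ends. As we shall see, \eqref{NPI} can be deduced from \cite{O1} by approximation. However, the approximating slices degenerate and none of them attains equality, so that spacelike rigidity gives no information about $\bN$. This leaves the question which is answered in this paper:
\begin{center}
Which null cones attain equality in \eqref{NPI}?
\end{center}

\subsection*{Main results}

Write the Schwarzschild metric of mass $m>0$ as
\begin{equation}\label{Schw}
\bar g_m=-\Big(1-\frac{2m}r\Big)dU^2-2\,dU\,dr+r^2\sigma,\qquad r\geq 2m,
\end{equation}
where $\sigma$ is the round metric on $\bbS^2$. A {\it Schwarzschild cone} is a null cone in \eqref{Schw} which starts at a cross-section of the horizon $\{r=2m\}$ and meets null infinity in a smooth cross-section. The remaining terminology is made precise in Section~\ref{sec:basic}.

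\begin{thm}\label{thm:main}
Let $\bN\subset\bar M^4$ be an asymptotically flat null cone on a weakly outer trapped sphere $\Si_0$, and suppose that the dominant energy condition holds along $\bN$. Then \eqref{NPI} holds, with equality if and only if the data of $\bN$ are those of a Schwarzschild cone of mass $m_B$.
\end{thm}

The {\it data} of $\bN$ are its affine structure together with the metrics, torsions and mean curvatures of its cross-sections. In particular, in the case of equality $\Si_0$ is a round MOTS and the Einstein tensor satisfies $G(\bL,\cdot)=0$, where $\bL$ generates $\bN$.

\begin{remark}
The conclusion cannot be strengthened.
\begin{enumerate}[(i)]
\item Every cross-section of the horizon which is sufficiently close to a sphere of symmetry generates a Schwarzschild cone. Hence the extremal cones form an infinite dimensional family, and in general they have shear.
\item The spacetime need not be Schwarzschild near $\bN$. If $m$ is replaced in \eqref{Schw} by a decreasing positive function of $U$, the dominant energy condition holds and every cone $\{U=\const,\ r\geq 2m(U)\}$ attains equality.
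\end{enumerate}
\end{remark}

The inequality in Theorem~\ref{thm:main} rests on \cite{O1}, which we quote as Theorem~\ref{thm:O}. The rigidity then follows from the next result, which is the core of the paper and is independent of \cite{O1}. We call data {\it admissible} if they satisfy the hypotheses of Theorem~\ref{thm:main}, and we denote by $E$ the Bondi energy in a fixed asymptotic frame.

\begin{thm}\label{thm:deform}
Let $D$ be admissible data which are not those of a Schwarzschild cone. Then there is a smooth family $(D_t)_{0\leq t<t_0}$ of admissible data with boundaries $\Si_t$ and $D_0=D$, in which metric, torsion and $G(\bL,\cdot)$ change only on a compact set, such that
\[
\frac d{dt}\Big|_{t=0}\bigg(E_t-\sqrt{\frac{|\Si_t|}{16\pi}}\bigg)<0.
\]
\end{thm}

The proof uses no monotone foliation. The constraint equations on $\bN$ are ordinary differential equations along the generators, and so are their adjoints. Solving the latter gives a vector field $\xi$ which is transversal to $\bN$. If the deficit cannot be decreased, we show that $\xi$ is a causal Killing field of a null dust spacetime containing $\bN$, and that $\Si_0$ lies on a non-degenerate Killing horizon. A priori, $\xi$ may become null on an arbitrary compact set. We overcome this with Sard's theorem, applied to the twist potential. The spacetime turns out to be static and vacuum, and hence it is Schwarzschild.

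The principle that mass minimisers are stationary is familiar for spacelike data, see Sudarsky--Wald \cite{SW}, Bartnik \cite{Ba}, Huang--Lee \cite{HL}, where null dust appears in this context, and Hirsch--Huang \cite{HH}. It is also the method of \cite{O2}. Killing fields of characteristic data were studied by Chru\'sciel--Paetz \cite{CP}. Our deduction of \eqref{NPI} uses the linear mechanism of the characteristic gluing of Aretakis--Czimek--Rodnianski \cite{ACR}, and it is a null analogue of the end replacement in \cite{O3}.

The same argument applies to a second problem. Brendle--Wang \cite{BW} conjectured the following Gibbons--Penrose inequality in Schwarzschild spacetime and proved it in four special cases. Its counterpart in Minkowski spacetime was recently proved by Wan--Wang \cite{WW}.

\begin{thm}\label{thm:GP}
Let $\Si_0\subset\{r>2m\}$ be a spacelike sphere in \eqref{Schw}, whose outgoing null cone is smooth and meets null infinity in a smooth cross-section. Normalise its generator by $\ip{\bL}{\partial_U}=-1$, and let $H$ be the mean curvature of $\Si_0$ in the cone. Then
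\begin{equation}\label{GP}
\int_{\Si_0}H\,d\mu+8\pi m\geq\sqrt{4\pi|\Si_0|},
\end{equation}
with equality if and only if $\Si_0$ is a sphere of symmetry.
\end{thm}

\section{Basic notions for null cones}\label{sec:basic}

\subsection*{Null data}

We use the sign conventions of \cite{LS}. A {\it null cone on $\Si_0$} is a smooth null hypersurface of the form
\[
\bN=\{(s,z)\in\bbR\times\bbS^2\colon s\geq\om_0(z)\},\qquad \Si_0=\partial\bN,
\]
where $\bL=\partial_s$ is future-directed and null, and $\bD_{\bL}\bL=0$. We call $s$ an {\it affine parameter}. Its level sets $\cS_s$ have the metric $g$, the area form $d\mu$, the Gauss curvature $K$, and a past-directed null normal $L$ with $\ip L\bL=1$. A prime denotes the Lie derivative along $\bL$. We put
\[
\bc=\tfrac12g',\qquad B=g^{-1}\bc,\qquad\bt=\tr B,\qquad\zeta(X)=\ip{\bD_X\bL}L,\qquad\theta=\dv_{\cS_s}L,
\]
and we abbreviate $\cD f=f'+\bt f$, so that $(f\,d\mu)'=\cD f\,d\mu$. The triple $D=(g,\zeta,\theta)$ constitutes the {\it data} of $\bN$. Its {\it source} $T=(a,J,b)$ consists of
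\[
a=G(\bL,\bL),\qquad J=G(\bL,\cdot)|_{T\cS_s},\qquad b=-G(\bL,L).
\]
The source is determined by the data through the null constraint equations, cf.~\cite{Sa,MS2},
\begin{align}
a&=-\bt'-|\bc|^2,\label{R}\\
J&=\cD\zeta+\dv\bc-d\bt,\label{C}\\
b&=K-\dv\zeta-|\zeta|^2-\cD\theta.\label{G}
\end{align}
Here $d$ and $\dv$ act on $\cS_s$. The dominant energy condition gives $G(\bL,w)\geq0$ for all future causal $w$. This is all we use of it, and it is equivalent to $T$ taking values in the convex cone
\[
\cC=\{(a,J,b)\colon a\geq0,\ b\geq0,\ |J|_g^2\leq2ab\}.
\]

A graph $\{s=\om(z)\}$ has the torsion $\zeta-\bc(\nabla\om,\cdot)$. Its {\it mean curvature} in $\bN$, i.e.\ the expansion of the null normal $\nu$ with $\ip\nu\bL=1$, is
\begin{equation}\label{graph}
H=\theta-\Delta\om-2\zeta(\nabla\om)+\tfrac12\bt|\nabla\om|^2,
\end{equation}
where $\nabla$ and $\Delta$ belong to the induced metric of the graph, cf.~\cite{MS1,RS}. We say that $\Si_0$ is {\it weakly outer trapped} if $H\leq0$ on $\Si_0$, and a MOTS if $H=0$. These formulae also determine how the data change with the affine parameter. We identify data which are related in this way.

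\subsection*{Stationary extensions}

We will work with abstract triples $(g,\zeta,\theta)$, whose source is defined by \eqref{R}--\eqref{G}. The following lemma places them in a spacetime.

\begin{lemma}\label{lem:stat}
Let $g$ be a family of metrics as above, $\alpha$ a function on $\bN$, and $Y$ a vector field tangent to the $\cS_s$. Put
\[
W=2\alpha-|Y|^2,\qquad\beta=ds-Y^\flat.
\]
Then the Lorentzian metric
\begin{equation}\label{hatg}
\hat g=-2\alpha\,du^2-2\,du\,ds+g(dz+Ydu,dz+Ydu)=-W\,du^2-2\,du\,\beta+g
\end{equation}
on $\bbR\times\bN$ has the Killing field $\xi=\partial_u=\alpha\bL+Y-L$, and it induces on $\{u=0\}$ the data $(g,\zeta,\theta)$ with
\begin{equation}\label{ind}
Y'=-2\zeta^\sharp,\qquad\theta=\alpha\bt+\dv Y.
\end{equation}
\end{lemma}

\begin{proof}
The field $\bL=\partial_s$ is minus the gradient of $u$ and is null, hence geodesic. The vector $\alpha\bL+Y-\xi$ is null, normal to $\cS_s$ and has product $1$ with $\bL$, so it equals $L$. Tracing the Killing equation over $T\cS_s$ gives the second identity. For a coordinate field $X$ on $\bbS^2$ we use $\bD_X\bL=BX+\zeta(X)\bL$ to get
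\[
\ip{\bD_X\xi}\bL=\zeta(X)-\bc(X,Y),\qquad\ip{\bD_{\bL}\xi}X=g(Y',X)+\bc(X,Y)+\zeta(X).
\]
The sum vanishes, which is the first identity.
\end{proof}

If $\bt>0$, then \eqref{ind} can be solved for $(\alpha,Y)$, and so every such triple is induced by a null hypersurface. Conversely, if a spacetime has a Killing field with $\ip\xi\bL=-1$ along $\bN$, then its flow brings the metric into the form \eqref{hatg}.

\subsection*{The Bondi mass}

In the following, the symbols $o(s^k)$ and $O(s^k)$ refer to components in fixed charts of $\bbS^2$, and they are required to persist under any number of derivatives $s\partial_s$ and $\partial_z$. The next definition is a smooth version of the one in \cite{MS1}.

\begin{defn}
The data $D$ are {\it asymptotically flat} if for some affine parameter
\begin{equation}\label{AF}
g=s^2\sigma+sC+o(s),\qquad\zeta=\frac{\zeta_1}s+o(s^{-1}),\qquad\theta=\frac1s+\frac{\theta_1}{s^2}+o(s^{-2}),
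\end{equation}
where $\sigma$ is the metric of the unit sphere $\bbS^2\subset\bbR^3$, and $C,\zeta_1,\theta_1$ are smooth tensors on $\bbS^2$. They are {\it admissible} if in addition $T\in\cC$ and $\Si_0$ is weakly outer trapped.
\end{defn}

Adding a function of $z$ to $s$ preserves the form of \eqref{AF}, and there is exactly one such shift for which $\tr_\sigma C=0$. We then call $s$ a {\it Bondi parameter} and define the Bondi energy and momentum by
\[
E=-\frac1{8\pi}\int_{\bbS^2}\theta_1\,d\sigma,\qquad P=-\frac1{8\pi}\int_{\bbS^2}\theta_1z\,d\sigma.
\]
The {\it Bondi mass} $m_B$ is the infimum of $E$ over all Bondi parameters. The next lemma is well known, cf.~\cite{MS1}. Operators applied to tensors on $\bbS^2$ refer to $\sigma$.

\begin{lemma}\label{lem:bondi}
Let $D$ be asymptotically flat with $T\in\cC$, and let $s$ be a Bondi parameter.
\begin{enumerate}[(i)]
\item There holds $\bt>0$ and $\zeta_1=\frac12\dv C$.
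\item The Bondi parameters are the functions $\tilde s=\psi s$, where $\psi=v_0-v\cdot z$, $v\in\bbR^3$ and $v_0=\sqrt{1+|v|^2}$. Their energies are $\tilde E=v_0E-v\cdot P$.
\item There holds $m_B>0$ if and only if $E>|P|$. In this case $m_B=\sqrt{E^2-|P|^2}$, and there is a Bondi parameter with $E=m_B$ and $P=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\bt=2/s+o(s^{-2})$, and $\bt'\leq0$ by \eqref{R}. Hence $\bt>0$. Moreover $a=o(s^{-3})$ and $b=O(s^{-3})$, so that $|J|_g=o(s^{-3})$. On the other hand, \eqref{C} gives $J=s^{-2}(\zeta_1-\frac12\dv C)+o(s^{-2})$.

(ii) The stated $\psi$ are precisely the positive functions for which $\psi^{-2}\sigma$ has curvature one. The level sets of $\tilde s$ are the graphs of $\om=\tilde s/\psi$. Their data are $\tilde\theta=\psi H$ and $\tilde\zeta=\zeta-\bc(\nabla\om,\cdot)-d\log\psi$, and they satisfy \eqref{AF} with $\psi^{-2}\sigma$ and $\psi^{-1}C$ in place of $\sigma$ and $C$. We multiply \eqref{graph} by $\bt=2/\om+o(\tilde s^{-2})$ and use $\int\om^{-1}\Delta\om=\int\om^{-2}|\nabla\om|^2$ to obtain
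\[
\int H\bt\,d\mu=8\pi+\frac2{\tilde s}\int_{\bbS^2}\big(\psi\theta_1+\sigma(\dv C,d\psi)\big)\,d\sigma+o(\tilde s^{-1}).
\]
The term involving $C$ integrates to zero, since the Hessian of $\psi$ is pure trace. The left hand side equals $8\pi-16\pi\tilde E/\tilde s+o(\tilde s^{-1})$, which proves the claim. This also shows that $\tilde E$ is the limit of the Hawking energies of the level sets.

(iii) This follows by minimising over $v$.
\end{proof}

\subsection*{Null cones in Schwarzschild spacetime}

Let $\bN$ be a null cone in \eqref{Schw} with $r\to\infty$ along all generators, and normalise $\ip\bL{\partial_U}=-1$. A generator with angular momentum $\ell$ has angular speed $\ell r^{-2}$ and satisfies
\[
(r')^2=1-\Big(1-\frac{2m}r\Big)\frac{\ell^2}{r^2},\qquad U'=\frac{\ell^2}{r^2(1+r')}
\]
for large $s$. Hence $U$, $r-s$ and the angular position $\Theta\in\bbS^2$ are smooth functions of $(1/s,z)$ up to $1/s=0$, and $s^{-2}g\to\Theta_\infty^*\sigma$. We say that $\bN$ {\it meets null infinity in a smooth cross-section} if this limit is non-degenerate, i.e.\ if $\Theta_\infty$ is a diffeomorphism.

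\begin{lemma}\label{lem:schw}
Such a cone is asymptotically flat, with $E=m$ and $P=0$. The tangential part $Y$ of $\partial_U$ satisfies $Y=O(s^{-2})$. Schwarzschild cones attain equality in \eqref{NPI}.
\end{lemma}

\begin{proof}
We may assume $\Theta_\infty=\mathrm{id}$ and $\tr_\sigma C=0$. The form $Y^\flat$ is the restriction of $-(1-2m/r)dU-dr$ to $\cS_s$. Hence $s^2Y$ is smooth in $1/s$, and $2\alpha=1-2m/s+O(s^{-2})$. Now \eqref{ind} gives \eqref{AF}, with $s^2Y\to\zeta_1^\sharp$ and
\[
\theta_1=-2m+\dv\zeta_1=-2m+\tfrac12\dv\dv C.
\]
Thus $E=m$ and $P=0$. Every cross-section of the horizon is a MOTS of area $16\pi m^2$.
\end{proof}

\section{Variation formulae}\label{sec:var}

In this section and the next we fix admissible data $D$ and a Bondi parameter, which defines $E$. We then shift the parameter so that $\Si_0=\{s=0\}$. This does not change $\bL$, and \eqref{AF} remains valid. We put
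\[
\kappa=\sqrt{\pi/|\Si_0|}.
\]

\subsection{Admissible variations}

\begin{defn}
An {\it admissible variation} of $D$ is a smooth family $(D_t)_{0\leq t<t_0}$ of admissible data on smoothly varying domains $\{s\geq\om_t\}$ with boundaries $\Si_t$, such that $D_0=D$ and $(g_t,\zeta_t,b_t)=(g,\zeta,b)$ outside a fixed compact set. A dot denotes the derivative at $t=0$. We call $D$ {\it critical} if every admissible variation satisfies
\[
8\pi\dot E-\kappa\,\frac d{dt}\Big|_{t=0}|\Si_t|\geq0.
\]
\end{defn}

The left hand side is $8\pi$ times the derivative in Theorem~\ref{thm:deform}. Hence we have to show that critical data are those of a Schwarzschild cone.

For an admissible variation, \eqref{G} shows that $(\theta_t-\theta)d\mu$ is independent of $s$ for large $s$. By \eqref{graph}, the difference $\theta_t-\theta$ is not affected there by shifting the parameter. Therefore
\begin{equation}\label{dE}
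8\pi(E_t-E)=-\int_{\cS_s}(\theta_t-\theta)\,d\mu\qquad\text{for large }s.
\end{equation}
The same reasoning proves the following lemma, in which $\Si_0$ need not be trapped.

\begin{lemma}\label{lem:shift}
Let $c\in C^\infty(\bbS^2)$. Replacing $\theta$ by $\theta-c\,d\mu_{\Si_0}/d\mu$ leaves $T$ unchanged, lowers the mean curvature of $\Si_0$ by $c$, and raises $8\pi E$ by $\int_{\Si_0}c\,d\mu$.
\end{lemma}

Taking $c=tH$, we see that the boundary of critical data is a MOTS. From now on we assume that $\theta=0$ on $\Si_0$.

Next we show that the conformal class of $g$ and the source can be varied freely. As in \cite{CH}, the form $J$ is transported with the metric, so that the energy condition is preserved.

\begin{lemma}\label{lem:free}
Let $\mathring k$ be a trace-free symmetric tensor on the $\cS_s$, and let $T_1=(a_1,J_1,b_1)$. Suppose that both are smooth with compact support in $\{s>0\}$, and that $T+tT_1\in\cC$ for small $t\geq0$. Then there is an admissible variation on $\{s\geq0\}$ with $\theta_t=0$ at $s=0$, such that $k=\dot g$ has the trace-free part $\mathring k$ and
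\[
\dot T=T_1+\big(0,\tfrac12k(J^\sharp,\cdot),0\big).
\]
\end{lemma}

\begin{proof}
Regard $\mathring k$ as an endomorphism. The metric $\tilde g_t=g(e^{t\mathring k}\cdot,\cdot)$ has the area form $d\mu$. Let $\tilde a_t$ be its right hand side in \eqref{R}. For $g_t=w^2\tilde g_t$ we have $a_t=\tilde a_t-2(w''+\bt w')/w$. We solve the linear equation
\[
2(w''+\bt w')=(\tilde a_t-a-ta_1)w
\]
backwards, with $w=1$ for large $s$. For small $t$ the solution is positive, and $a_t=a+ta_1$.

With $A_t=we^{t\mathring k/2}$ we have $g_t=g(A_t\cdot,A_t\cdot)$. Put $J_t=(J+tJ_1)\circ A_t$ and $b_t=b+tb_1$. Then $|J_t|_{g_t}=|J+tJ_1|_g$, so the energy condition holds. We solve \eqref{C} backwards with $\zeta_t=\zeta$ for large $s$, and then \eqref{G} forwards with $\theta_t=0$ at $s=0$. For large $s$ the form $(\theta_t-\theta)d\mu$ is independent of $s$, so the data are asymptotically flat.
\end{proof}

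\subsection{The first variation of the Bondi energy}

For a variation as in Lemma~\ref{lem:free}, we write $\iint$ for the integral over $\{0\leq s\leq s_1\}$ with respect to $d\mu\,ds$, where $s_1$ is large and $d\mu$ belongs to the metric under consideration. We integrate \eqref{G} as in \cite{LV,Be,MS2}. The Gauss--Bonnet theorem and \eqref{dE} give
\begin{equation}\label{Eint}
8\pi E_t=\const+\iint\big(|\zeta_t|^2+b_t\big).
\end{equation}

Let $\alpha$ be any function and let $Y$ be any solution of $Y'=-2\zeta^\sharp$. Both are kept fixed during the variation. We define
\[
T[\xi]=\alpha a+J(Y)+b,\qquad I(g,\zeta)=\iint\big(|\zeta|^2-\alpha a-J(Y)\big),
\]
where $a$ and $J$ are given by \eqref{R} and \eqref{C}. Let $\hat G$ be the Einstein tensor of the metric \eqref{hatg}, and $\hat G^T$ its restriction to $T\cS_s$.

\begin{lemma}\label{lem:I}
There is a tensor $Q_0$, which does not depend on $\alpha$, such that
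\begin{equation}\label{GT}
g^{-1}\hat G^T=(\cD\cD\alpha-\alpha a)\,\mathrm{id}-2\cD(\alpha B)+Q_0.
\end{equation}
If $\alpha$ and $Y$ vanish on $\Si_0$, then every variation of $(g,\zeta)$ supported in $\{0\leq s<s_1\}$ satisfies, with $k=\dot g$,
\begin{equation}\label{dI}
\dot I=\frac12\iint\ip{\hat G^T}k+\frac12\int_{\Si_0}\alpha'\tr k\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that either $\alpha$ and $Y$ vanish on $\Si_0$, or the variation vanishes near $\Si_0$. Integration by parts gives
\[
I=\const+\iint\Big(\alpha\big(\bt'+|\bc|^2\big)+|\zeta|^2+\zeta(Y')+\ip\bc{\nabla Y^\flat}-\bt\dv Y\Big).
\]
The derivative with respect to $\zeta$ vanishes, because $Y'=-2\zeta^\sharp$. Put $h=\frac12\tr k$. The variations of $d\mu$, $\bt$ and $|\bc|^2$ are $h\,d\mu$, $h'$ and $\tr(B(g^{-1}k)')$. Hence the term involving $\alpha$ contributes
\begin{align*}
&\iint\Big(\alpha h''+\alpha\tr\big(B(g^{-1}k)'\big)-\alpha ah\Big)\\
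&\qquad=\iint\Big((\cD\cD\alpha-\alpha a)h-\tr\big(\cD(\alpha B)g^{-1}k\big)\Big)+\int_{\Si_0}\alpha'h\,d\mu.
\end{align*}
In the remaining terms, $k'$ only occurs multiplied by $\nabla Y$, so they give no boundary contribution. Thus \eqref{dI} holds with a symmetric tensor $Q$ of the form \eqref{GT} in place of $\hat G^T$.

To identify $Q$, let $k$ have compact support in $\{0<s<s_1\}$. Let $\hat g_t$ be the metric \eqref{hatg} built from $(g+tk,\alpha,Y)$, with $u$ taken modulo $1$, and let $\zeta_t$ be its torsion. The volume form is $du\,ds\,d\mu$. By $\xi=\alpha\bL+Y-L$ and the integral of \eqref{G},
\[
\iint\hat G_t(\bL,\xi)=\const-I(g+tk,\zeta_t).
\]
On the other hand, $\hat G_t(\bL,\xi)=\Rc_t(\bL,\xi)+\frac12\hat R_t$, where $\Rc_t$ and $\hat R_t$ are the Ricci and scalar curvature of $\hat g_t$. Since $\xi$ is Killing and $\bL$ is a gradient, $\Rc_t(\bL,\xi)$ is the spacetime divergence of $\bD_{\bL}\xi$. Its integral therefore does not depend on $t$. The variation of $\hat g_t$ annihilates $\bL$ and $L$ and equals $k$ on $T\cS_s$. The first variation of the Einstein--Hilbert action now gives $\dot I=\frac12\iint\ip{\hat G^T}k$. Hence $Q=\hat G^T$.
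\end{proof}

We now choose $\alpha$ and $Y$. Define
\[
Q_\xi=\hat G^T+\tfrac12\big(J\otimes Y^\flat+Y^\flat\otimes J\big)+T[\xi]\,g.
\]
By \eqref{GT}, the equation $\tr Q_\xi=0$ is a linear inhomogeneous ordinary differential equation for $\alpha$ along the generators, with leading term $2\alpha''$. Hence there is a unique smooth solution $(\alpha,Y)$ on $\bN$ of
\begin{equation}\label{mult}
Y'=-2\zeta^\sharp,\quad Y|_{\Si_0}=0,\qquad\quad\tr Q_\xi=0,\quad\alpha|_{\Si_0}=0,\quad\alpha'|_{\Si_0}=\kappa.
\end{equation}

\begin{prop}\label{prop:first}
With the choice \eqref{mult}, the variation of Lemma~\ref{lem:free} satisfies
\[
8\pi\dot E-\kappa\,\frac d{dt}\Big|_{t=0}|\Si_t|=\iint\Big(\tfrac12\ip{Q_\xi}{\mathring k}+T_1[\xi]\Big).
\]
\end{prop}

\begin{proof}
By \eqref{Eint} we have $8\pi E_t=\const+I(g_t,\zeta_t)+\iint T_t[\xi]$. The derivative of the last term is
\[
\iint\Big(T_1[\xi]+\tfrac12k(J^\sharp,Y)+\tfrac12T[\xi]\tr k\Big).
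\]
We add \eqref{dI}, whose boundary term is $\kappa$ times the variation of the area, and use $\tr Q_\xi=0$.
\end{proof}

\section{Critical null cones and proof of Theorem~\ref{thm:deform}}\label{sec:crit}

Throughout this section $D$ is critical, $(\alpha,Y)$ solves \eqref{mult}, and $\hat g$, $\xi$, $W$, $\beta$ are as in Lemma~\ref{lem:stat}. Note that $W=-\ip\xi\xi$. The metric $\hat g$ induces the data $(g,\zeta,\hat\theta)$ with $\hat\theta=\alpha\bt+\dv Y$, whose source we denote by $(a,J,\hat b)$. We do not know yet that $\hat\theta=\theta$.

\subsection*{The Einstein equations}

\begin{lemma}\label{lem:EL}
There holds $W\geq0$, $aW=0$, and
\[
T=a\,(1,-Y^\flat,\alpha),\qquad\hat G^T=a\,Y^\flat\otimes Y^\flat.
\]
In particular, $T=0$ near $\Si_0$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:first} three times. With $T_1=0$ and arbitrary $\pm\mathring k$ we get $Q_\xi=0$. Now let $\mathring k=0$ and let $\phi\geq0$ be a test function. The choice $T_1=\phi\,(1,-Y^\flat,\frac12|Y|^2)\in\cC$ has $T_1[\xi]=\frac12\phi W$, and hence $W\geq0$. The choice $T_1=-\phi T$ gives $T[\xi]\leq0$.

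Where $a=0$, we have $J=0$ and $0\leq b=T[\xi]\leq0$. Where $a>0$,
\[
0\geq T[\xi]=\frac{aW}2+\frac{|J+aY^\flat|^2}{2a}+\Big(b-\frac{|J|^2}{2a}\Big),
\]
so all three terms vanish. This proves the claims about $W$ and $T$, and the formula for $\hat G^T$ is then the equation $Q_\xi=0$. Finally, $W=2\kappa s+O(s^2)$ as $s\to0$, so $a=0$ near $\Si_0$.
\end{proof}

\begin{lemma}\label{lem:bdry}
On $\Si_0$ there holds $K+\dv\zeta-|\zeta|^2=\kappa\bt$ and $\hat b=0$.
\end{lemma}

\begin{proof}
Since $T=0$ near $\Si_0$, the data extend smoothly to $\{s>-\epsilon\}$ with $T=0$ for $s\leq0$. Indeed, we extend $g$ arbitrarily, correct it by a conformal factor as in Lemma~\ref{lem:free}, and solve \eqref{C} and \eqref{G}.

Let $\om\in C^\infty(\bbS^2)$ and let $H_t$ be the mean curvature of $\Si_t=\{s=t\om\}$. On $\{s\geq t\om\}$ we apply Lemma~\ref{lem:shift} with $c=H_t$. This gives an admissible variation with $8\pi(E_t-E)=\int_{\Si_t}H_t\,d\mu$. By \eqref{graph} and \eqref{G},
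\[
\dot H=-\Delta\om-2\zeta(\nabla\om)+(K-\dv\zeta-|\zeta|^2)\om,
\]
which is the stability operator of \cite{LS} applied to $\om$. Since $H_0=0$, criticality yields
\[
\int_{\Si_0}\big(K+\dv\zeta-|\zeta|^2-\kappa\bt\big)\om\,d\mu\geq0
\]
for all $\om$, and the first claim follows. On $\Si_0$ we have $\hat\theta=0$ and $\hat\theta'=\kappa\bt-2\dv\zeta$. Inserting this into \eqref{G} gives the second claim.
\end{proof}

\begin{prop}\label{prop:einstein}
There holds $\hat G=a\,\xi^\flat\otimes\xi^\flat$ and $\Rc(\xi,\cdot)=0$, and $\hat g$ induces the data $D$. Moreover, as $s\to\infty$,
\begin{equation}\label{decay}
Y=O(s^{-2}),\qquad W=1+O(s^{-1}).
\end{equation}
\end{prop}

\begin{proof}
Put $\cE=\hat G-a\,\xi^\flat\otimes\xi^\flat$. The divergence of the second term is $\frac12a\,dW$. It vanishes, because $W=0$ on the open set $\{a>0\}$. Hence $\cE$ is divergence-free. By Lemma~\ref{lem:EL}, the restriction of $\cE$ to the level sets of $u$ is zero. After raising indices we may therefore write $\cE=\bL\otimes Z+Z\otimes\bL$ with a smooth vector field $Z$, and
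\begin{equation}\label{bianchi}
\bD_{\bL}Z+\bt Z+\bD_Z\bL+(\dv_{\hat g}Z)\bL=0.
\end{equation}

We claim that $Z=0$ on $\{s=0\}$. There $\xi^\flat=-ds$, so this hypersurface is null and generated by $\xi=-L$. We have $(\bD_\xi\xi)^\flat=\frac12dW=-\kappa\xi^\flat$. As $\kappa$ is constant, $e^{\kappa u}\xi$ is an affine generator, whose parameter is a function of $u$. The metric and torsion of the cross-sections $\{u=\const\}$ do not depend on $u$. Hence \eqref{R} and \eqref{C}, applied to $\{s=0\}$, show that $\hat G(\xi,\cdot)$ vanishes on the tangent space of this hypersurface. In addition, $\hat G(\xi,\bL)=\hat b=0$ by Lemma~\ref{lem:bdry}. Thus $\cE(\xi,\cdot)=0$, i.e.\ $Z=\ip Z\xi\bL$. Taking the product with $\xi$ gives $Z=0$.

We now use \eqref{bianchi} three times. Its product with $\bL$ is $\cD\ip Z\bL=0$. Hence $\ip Z\bL=0$ and $Z=Z^T+\phi\bL$ with $Z^T\in T\cS_s$. Its tangential part then reads $\cD Z^T+2BZ^T=0$, so $Z^T=0$. What remains is $\cD\phi=0$. Therefore $\cE=0$. Since $aW=0$, the scalar curvature vanishes and $\Rc(\xi,\cdot)=0$.

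In particular $\hat b=a\alpha=b$. By \eqref{G} we get $\cD(\hat\theta-\theta)=0$, and hence $\hat\theta=\theta$.

Finally, $Y'=O(s^{-3})$ by \eqref{AF}, so $Y=Y_\infty+O(s^{-2})$ with a vector field $Y_\infty$ on $\bbS^2$. Thus $\alpha=(\theta-\dv Y)/\bt=O(s)$. The inequality $|Y|_g^2\leq2\alpha$ forces $Y_\infty=0$, and then the same formula gives $2\alpha=1+O(s^{-1})$.
\end{proof}

\subsection*{Staticity}

The set $\cZ=\{W=0\}\subset\bN$ is compact, and $\Si_0$ is an isolated component of it. On its complement we write
\begin{equation}\label{KK}
\hat g=-W(du+\eta)^2+\gamma,\qquad\eta=\frac\beta W,\qquad\gamma=g+\frac{\beta^2}W.
\end{equation}
By \eqref{AF} and \eqref{decay}, in the coordinates $y=sz\in\bbR^3$ we have
\begin{equation}\label{decay2}
\gamma_{ij}=\delta_{ij}+O(|y|^{-1}),\qquad|d\eta|_\gamma=O(|y|^{-2}),
\end{equation}
with the corresponding decay of all derivatives. From here to the end of this section, $d$ is the full exterior derivative.

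The classical staticity argument, see \cite{He}, requires $\xi$ to be timelike outside the horizon. We localise it in the range of the twist potential.

\begin{lemma}\label{lem:twist}
There holds $\xi^\flat\wedge d\xi^\flat=0$.
\end{lemma}

\begin{proof}
The twist form $\varpi=*(\xi^\flat\wedge d\xi^\flat)$ of a Killing field satisfies $d\varpi=\pm2*(\xi^\flat\wedge\Rc(\xi,\cdot))$, see \cite{He}. Hence it is closed. It is invariant under $\xi$ and annihilates $\xi$, and $\bN$ is simply connected. So $\varpi=d\Psi$ with $\Psi\in C^\infty(\bN)$. On $\bN\setminus\cZ$ we obtain from \eqref{KK}, for a suitable orientation of $\bN$,
\begin{equation}\label{twist}
d\Psi=W^{3/2}*_\gamma d\eta.
\end{equation}
By \eqref{decay2}, $\Psi$ tends to a constant $\Psi_\infty$ at infinity.

We claim that $d\Psi=0$ on $\cZ$. On $\Si_0$ this holds because $\xi$ is normal to the hypersurface $\{s=0\}$. At any other point of $\cZ$, the function $W$ has an interior minimum. Complete the null vectors $\xi,\bL$ by orthonormal vectors $e_1,e_2$ orthogonal to both. The Hessian of $W$ is non-negative and annihilates $\xi$, and hence
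\[
\Box W=\bD^2W(e_1,e_1)+\bD^2W(e_2,e_2)\geq0.
\]
The two-form $F=\bD\xi^\flat$ satisfies $F(\xi,\cdot)=\frac12dW=0$ at this point. The Bochner formula for Killing fields gives
\[
\Box W=-2F_{\mu\nu}F^{\mu\nu}+2\Rc(\xi,\xi)=-4F(e_1,e_2)^2.
\]
Thus $F$ vanishes on $\xi^\perp$. This means $\xi^\flat\wedge F=0$ and proves the claim.

Suppose that $\Psi$ is not constant. By Sard's theorem it attains a regular value $c\neq\Psi_\infty$. By the claim, $c$ does not belong to the compact set $\Psi(\cZ)\cup\{\Psi_\infty\}$. Let $\phi\geq0$ be a test function on the complement of this set with $\phi(c)>0$. Then $\phi(\Psi)$ has compact support in $\bN\setminus\cZ$. By \eqref{twist} and Stokes' theorem,
\[
\int\phi(\Psi)W^{-3/2}|d\Psi|_\gamma^2\,d\mathrm{vol}_\gamma=\int\phi(\Psi)\,d\Psi\wedge d\eta=-\int d\big(\phi(\Psi)\,d\Psi\wedge\eta\big)=0.
\]
This is impossible, since $c$ is an attained regular value. Hence $\varpi=0$.
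\end{proof}

\begin{lemma}\label{lem:timelike}
There holds $W>0$ on $\{s>0\}$, and $\hat g$ is a vacuum metric.
\end{lemma}

\begin{proof}
On $\{W>0\}$ we have $a=0$ and $d\eta=0$. So $\gamma$ and $V=\sqrt W$ solve the static vacuum equations
\begin{equation}\label{static}
V\Rc_\gamma=\nabla_\gamma^2V,\qquad\Delta_\gamma V=0.
\end{equation}
We argue as in the Vishveshwara--Carter lemma, cf.~\cite{He}. Since $\xi^\flat=-(W\,du+\beta)$, Lemma~\ref{lem:twist} says that
\[
\beta\wedge d\beta=0,\qquad W\,d\beta=dW\wedge\beta
\]
on $\bN$. As $\beta(\bL)=1$, the kernel of $\beta$ defines a foliation transversal to the generators. Inserting $\bL$ into the second identity gives $dW=-W\,d\beta(\bL,\cdot)$ on $\ker\beta$. Hence the compact set $\cZ'=\cZ\setminus\Si_0$ is a union of leaves.

Suppose that $\cZ'\neq\emptyset$. Its projection to $\bbS^2$ is open and closed, so every generator meets $\cZ'$. Let $\om(z)>0$ be the first parameter at which this happens. The function $\om$ is lower semicontinuous because $\cZ'$ is compact. It is upper semicontinuous because the leaves are locally graphs. Thus $V$ is positive and harmonic on the relatively compact domain $\{0<s<\om\}$ and vanishes on its boundary. This contradicts the strong maximum principle. Hence $\cZ=\Si_0$ and $a=0$.
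\end{proof}

We use the static uniqueness theorem of Israel \cite{Is} and Bunting--Masood-ul-Alam \cite{BM} in the following form. The asymptotic expansions assumed in these papers follow from the stated decay by \cite{BS}.

\begin{thm}\label{thm:israel}
Let $(\gamma,V)$ solve \eqref{static} on $[0,\infty)\times\bbS^2$, smoothly up to the boundary, with $V=0$ on the boundary and $V>0$ elsewhere. Suppose that $\gamma_{ij}-\delta_{ij}$ and $V-1$ are $O(|y|^{-1})$ in a chart at infinity, with the corresponding decay of all derivatives. Then $(\gamma,V)$ is isometric to the exterior of a static Schwarzschild slice of some mass $m>0$, with $V^2=1-2m/r$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:deform}]
Let $D$ be critical. We have $W=sq$ and $Y^\flat=s\upsilon$ with a smooth function $q>0$ and a smooth form $\upsilon$. In the coordinate $\varrho=\sqrt s$,
\[
\gamma=g+q^{-1}(2\,d\varrho-\varrho\upsilon)^2,\qquad V=\varrho\sqrt q.
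\]
These expressions are smooth across $\varrho=0$, and $\varrho\mapsto-\varrho$ is an isometry. Theorem~\ref{thm:israel} gives $m>0$ and coordinates $(r,\Theta)$ on $\{s>0\}$ with
\[
W=1-\frac{2m}r,\qquad\gamma=\frac{dr^2}W+r^2\Theta^*\sigma.
\]
In particular $|\Si_0|=16\pi m^2$ and $\kappa=1/(4m)$.

We check the regularity at $\Si_0$ in the coordinates $(s,z)$. The function $r=2m/(1-W)$ is smooth, and $dr=4m\kappa\,ds=ds$ on $\Si_0$. Near $\Si_0$, the map $\Theta$ is the nearest point projection onto $\Si_0$, followed by a homothety. It is smooth and even in $\varrho$, and hence smooth in $s$. So $(r,\Theta)\colon\bN\to[2m,\infty)\times\bbS^2$ is a diffeomorphism. The closed form
\[
\eta-\frac{dr}W=\frac{ds-Y^\flat-dr}W
\]
is smooth up to $\Si_0$, because its numerator vanishes there. Hence it equals $dU_0$ with $U_0\in C^\infty(\bN)$. Putting $U=u+U_0$ turns \eqref{KK} into \eqref{Schw}.

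Thus $\bN=\{u=0\}$ is embedded in Schwarzschild spacetime with $\Si_0$ on the horizon, and the induced data are $D$ by Proposition~\ref{prop:einstein}. Along the generators we have $r\to\infty$ and $\ip\bL{\partial_U}=-1$, and $s^{-2}g$ has a non-degenerate limit. Hence $\bN$ is a Schwarzschild cone.
\end{proof}

\section{Spacelike approximation and proof of Theorem~\ref{thm:main}}\label{sec:glue}

To apply Theorem~\ref{thm:deform}, we need \eqref{NPI} for all admissible data. We deduce it from the following special case of the main theorem of \cite{O1}.

\begin{thm}[\cite{O1}]\label{thm:O}
Consider a smooth spacelike initial data set on $\Omega\cong[0,\infty)\times\bbS^2$, which satisfies the dominant energy condition and agrees outside a compact set with a static Schwarzschild slice of mass $m>0$. Suppose that the future outward null expansion of $\partial\Omega$ is non-positive. Then $16\pi m^2\geq A_{\min}$, where $A_{\min}$ is the infimum of the areas of the closed surfaces which bound a neighbourhood of infinity in $\Omega$, with parts on $\partial\Omega$ counted.
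\end{thm}

By time reversal, the same holds if the past outward expansion is non-positive.

We first make the energy condition strict. The {\it margin} of $T$ is its distance from the complement of $\cC$ in the norm $(a^2+|J|_g^2+b^2)^{1/2}$. We call admissible data {\it strict} if the margin is positive everywhere and at least $cs^{-7/2}$ for large $s$, with some $c>0$. This does not depend on the Bondi parameter, since a change of it acts on $T$ by automorphisms of $\cC$ which are uniformly bounded together with their inverses.

\begin{lemma}\label{lem:strict}
Let $D$ be admissible and $p>0$. Then there are strict data with the same boundary area, the same momentum $P$, and the energy $E+p$.
\end{lemma}

\begin{proof}
Let $s$ be a Bondi parameter and choose $c$ with $s+c\geq2$ on $\bN$. Put
\[
\phi(s)=s-\epsilon(s+c)^{-1/2},\qquad q(s)=p\big(2-(s+c)^{-1/2}\big).
\]
On $\{\phi(s)\geq\om_0\}$ we define
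\[
\tilde g=g\circ\phi,\qquad\tilde\zeta=\zeta\circ\phi,\qquad\tilde\theta=\frac{\theta\circ\phi}{\phi'}-q\,\frac{d\sigma}{d\tilde\mu}.
\]
These data satisfy \eqref{AF} with the coefficients $C$, $\zeta_1$ and $\theta_1-2p$. By \eqref{R}--\eqref{G}, with the old quantities evaluated at $\phi(s)$,
\[
\tilde T=\big((\phi')^2a,\ \phi'J,\ b\big)+\Big(-\phi''\bt,\ 0,\ \frac{\phi''\theta}{(\phi')^2}+q'\frac{d\sigma}{d\tilde\mu}\Big).
\]
The first summand lies in $\cC$. If $\epsilon>0$ is small compared with $p$, then both non-zero entries of the second one are bounded below by a positive multiple of $(s+c)^{-7/2}$. The boundary metric is unchanged. By \eqref{graph} its mean curvature is $H+O(\epsilon)-q\,d\sigma/d\tilde\mu$, which is negative for small $\epsilon$.
\end{proof}

Now let $D$ be strict with $E=m>0$ and $P=0$, and let $m_1>m$. We rescale by a small factor $\la>0$, putting
\[
x=\la s,\qquad D^\la=(\la^2g,\ \zeta,\ \la^{-1}\theta).
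\]
The spacetime to which we glue is a Schwarzschild spacetime surrounded by a shell of matter. Choose a smooth function $M(r)$ with $M=m$ for $r\leq2$, $M'>0$ on $(2,9)$ and $M=m_1$ for $r\geq9$. With $\Lambda(r)=\int_2^rM'(\rho)\rho^{-1}d\rho$ we define, for $r>1/2$,
\[
\bar g^\la=-e^{2\la\Lambda}\Big(1-\frac{2\la M}r\Big)dt^2+\Big(1-\frac{2\la M}r\Big)^{-1}dr^2+r^2\sigma.
\]
The slices $\{t=\const\}$ are totally geodesic. They have scalar curvature $4\la M'r^{-2}\geq0$, and they are Schwarzschild of mass $\la m_1$ for $r\geq9$. The Einstein tensor is
\begin{equation}\label{dust}
G^\la=2\la M'r^{-2}\,dt^2+O(\la^2).
\end{equation}
Hence $\bar g^\la$ satisfies the dominant energy condition on any given compact subinterval of $\{2<r<9\}$, once $\la$ is small.

\begin{lemma}\label{lem:glue}
For small $\la$ there are data on $N^\la=\{\la\om_0\leq x\leq8\}$ with $\bt>0$ and positive margin, which equal $D^\la$ for $x\leq2$. For $x\geq5$ they are induced by a null hypersurface $N_*$ of $\bar g^\la$ with $\ip\bL{\partial_t}=-1$. This hypersurface is defined for $1\leq x\leq8$, and it is smoothly $O(\la)$-close to the cone $\{t=r=x\}$.
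\end{lemma}

\begin{proof}
All expansions are taken in $C^\infty([1,8]\times\bbS^2)$, around the data $D^0=(x^2\sigma,0,1/x)$ of the Minkowski cone.

{\it Step 1: The linearised constraints.} For a perturbation $(x^2k,\dot\zeta,\dot\theta)$ of $D^0$ with $\tr_\sigma k=0$, equations \eqref{R}--\eqref{G} give
\[
\dot a=0,\qquad\dot J=x^{-2}(x^2\dot\zeta)'+\tfrac12\dv k',\qquad x^2\dot b=\tfrac12\dv\dv k-\dv\dot\zeta-(x^2\dot\theta)',
\]
where $\dv$ refers to $\sigma$. Let $S$ be a trace-free symmetric tensor on $\bbS^2$ and $\Phi$ a function of $x$. Substitution shows that the perturbations
\begin{align*}
\dot D[C,\theta_1]&=\Big(xC,\ \frac{\dv C}{2x},\ \frac{\theta_1}{x^2}\Big),\\
\dot D_\Phi&=\Big(x\Phi'S,\ \Big(\frac\Phi{x^2}-\frac{\Phi'}{2x}\Big)\dv S,\ \frac\Phi{x^3}\dv\dv S\Big)
\end{align*}
have vanishing linearised source. We choose $\Phi=0$ for $x\leq3$ and $\Phi=x$ for $x\geq4$. Then $\dot D_\Phi=\dot D[S,\dv\dv S]$ for $x\geq4$. By \eqref{AF} and Lemma~\ref{lem:bondi},
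\begin{equation}\label{exp1}
D^\la=D^0+\la\dot D[C,\theta_1]+o(\la).
\end{equation}

{\it Step 2: The hypersurface $N_*$.} For $f\in C^\infty(\bbS^2)$ put $C_f=2\nabla^2f-(\Delta f)\sigma$, so that $\dv C_f=d(\Delta f+2f)$. In Minkowski spacetime consider
\[
X_f(x,z)=\Big(x-f-\tfrac12\Delta f,\ \big(x-\tfrac12\Delta f\big)z+\nabla f\Big).
\]
There holds $\partial_xX_f=(1,z)$, and for $e\in T_z\bbS^2$,
\[
dX_f(e)=-\tfrac12\dv C_f(e)\,(1,z)+\big(0,(x+\tfrac12C_f)e\big).
\]
For small $f$ this is a null hypersurface with $g=x^2\sigma+xC_f+\frac14C_f^2$. The Killing field $\partial_t$ has $Y^\flat=\frac12\dv C_f$ and $2\alpha=1+|Y|^2$. By \eqref{ind}, the part of the data which is linear in $f$ is $\dot D[C_f,\frac12\dv\dv C_f]$.

Let $N_*$ be generated by the outgoing null geodesics of $\bar g^\la$ normal to the surface $X_{\la f}(1,\cdot)$. We parametrise them affinely, with $\ip\bL{\partial_t}=-1$ and with $x=1$ on this surface. The resulting data $D_*^\la$ depend smoothly on the metric and on the initial surface, and the two first order contributions add up. If $f=0$, then for $x\leq2$ we obtain the symmetric Schwarzschild data $D^0+\la\dot D[0,-2m]$. Therefore
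\begin{equation}\label{exp2}
D_*^\la=D^0+\la\dot D\big[C_f,\tfrac12\dv\dv C_f-2m\big]+\la\dot D_M+O(\la^2),
\end{equation}
where $\dot D_M$ vanishes for $x\leq2$. By \eqref{dust}, the linearised source of $\dot D_M$ is
\[
\dot T_M=M'(x)\,x^{-2}\,(2,0,1)\in\cC.
\]

{\it Step 3: Matching.} Since $E=m$ and $P=0$, the right hand side of
\[
\tfrac12\Delta(\Delta+2)f=\dv\dv C-\theta_1-2m
\]
is orthogonal to $1,z^1,z^2,z^3$. Hence there is a smooth solution $f$. With $S=C_f-C$, the equation says that for $x\geq4$
\begin{equation}\label{match}
\dot D[C,\theta_1]+\dot D_\Phi=\dot D\big[C_f,\tfrac12\dv\dv C_f-2m\big].
\end{equation}
Let $\rho(x)$ be a cut-off function with $\rho=0$ for $x\leq4$ and $\rho=1$ for $x\geq5$. We define the glued data by
\[
(1-\rho)\big(D^\la+\la\dot D_M+\la\dot D_\Phi\big)+\rho D_*^\la.
\]
They have $\bt>0$ for small $\la$, and they equal $D^\la$ for $x\leq2$.

On $\{2\leq x\leq3\}$ their source is $T(D^\la)+\la\dot T_M+O(\la^2)$. Here $T(D^\la)$ is of size $O(\la)$, and its margin is at least $c\la^{3/2}$ by strictness. The change of the metric in the definition of $\cC$ affects this margin by $O(\la^2)$. Hence the margin is positive for small $\la$.

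On $\{3\leq x\leq8\}$, equations \eqref{exp1}--\eqref{match} show that the glued data are
\[
D^0+\la\big(\dot D[C,\theta_1]+\dot D_\Phi+\dot D_M\big)+o(\la).
\]
Their source $\la\dot T_M+o(\la)$ has positive margin, since $M'>0$ on $[3,8]$.
\end{proof}

\begin{prop}\label{prop:ineq}
All admissible data satisfy \eqref{NPI}.
\end{prop}

\begin{proof}
Suppose not. If $E>|P|$, we apply Lemma~\ref{lem:strict} with small $p$. Otherwise we apply it with $p$ slightly larger than $|P|-E$. By Lemma~\ref{lem:bondi}, we obtain strict data with $P=0$ and
\[
0<E=m<m_1<\sqrt{|\Si_0|/16\pi}
\]
for some $m_1$. We fix a small $\la$ and take the data on $N^\la$ from Lemma~\ref{lem:glue}.

For $x\geq5$ the Killing field $\partial_t$ determines $(\alpha,Y)$, and we extend this pair to $N^\la$ by \eqref{ind}. Lemma~\ref{lem:stat} gives a stationary metric on $\bbR\times N^\la$ which induces the glued data. For $x\geq5$ it is a portion of $\bar g^\la$, and we attach the exterior of that portion. Let $\tau=x+O(\la)$ be the restriction of $t$ to $N_*$. For $x\geq5$ we have $t=u+\tau$ and $\xi^\flat=-W\,dt$, and hence $\beta=W\,d\tau$.

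The function $v=(1-\rho)(x-\la\om_0)+\rho\tau$ vanishes on the inner boundary and has $v'>0$. For small $\delta>0$ choose a smooth function $F$ with
\[
F(0)=0,\qquad\delta\leq F'\leq1,\qquad F'=\delta\ \text{on }[0,6],\qquad F'=1\ \text{on }[7,\infty).
\]
On the hypersurface $\{u=-F(v)\}$ the function $t$ is constant for $v\geq7$. We continue it to infinity as a level set of $t$ and call the result $\Omega$. By \eqref{hatg}, its metric over $N^\la$ is
\[
g+2F'\,dv\,\beta-W(F')^2dv^2.
\]
For $x\geq5$ this equals $g+WF'(2-F')\,d\tau^2$. On the compact set $\{v\leq6\}$ it is at least $(1-c\delta)g+c^{-1}\delta\,dx^2$ for small $\delta$, where $c$ does not depend on $\delta$. Thus $\Omega$ is spacelike, and its metric dominates $(1-c\delta)g$.

We verify the hypotheses of Theorem~\ref{thm:O}. On $\{v\leq6\}$, a future normal of $\Omega$ is $n=\bL-\delta\,\mathrm{grad}\,v$. The Einstein tensor does not depend on $u$, and the margin is positive. Hence for small $\delta$ we have $G(n,w)\geq0$ for all future causal $w$, which is the dominant energy condition for $\Omega$. For $5\leq x\leq8$ this condition follows from \eqref{dust}. Further out, $\Omega$ is totally geodesic with non-negative scalar curvature. The boundary of $\Omega$ is the rescaled surface $\Si_0$. Its past outward expansion is a positive multiple of $H\leq0$.

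It remains to estimate $A_{\min}$. Let $\Pi\colon\Omega\to\bbS^2$ be the projection $(x,z)\mapsto z$ for $x\leq15/2$. For larger $x$ this projection is $O(\la)$-close to the radial projection, and $\Omega$ is almost Euclidean. So we can extend $\Pi$ smoothly, with a differential on the remaining part which is bounded independently of $\la$ and $\delta$. Let $d\mu_0=O(\la^2)\,d\sigma$ be the area form of $\partial\Omega$. Since $\bt>0$, we have $d\mu_0\leq d\mu$ on $N^\la$. Hence the closed form $\Pi^*d\mu_0$ has comass at most $(1-c\delta)^{-1}$ for $x\leq15/2$, and $O(\la^2)\leq1$ elsewhere. By Stokes' theorem, its integral over every enclosing surface is $\la^2|\Si_0|$. Theorem~\ref{thm:O} gives
\[
16\pi\la^2m_1^2\geq A_{\min}\geq(1-c\delta)\la^2|\Si_0|.
\]
Letting $\delta\to0$ contradicts the choice of $m_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality is Proposition~\ref{prop:ineq}, and Schwarzschild cones attain equality by Lemma~\ref{lem:schw}. Suppose that equality holds. By Lemma~\ref{lem:bondi}, there is a Bondi parameter with $E=m_B=\sqrt{|\Si_0|/16\pi}$. By Proposition~\ref{prop:ineq}, every admissible variation satisfies $E_t\geq\sqrt{|\Si_t|/16\pi}$. Hence the data are critical, and by Theorem~\ref{thm:deform} they are those of a Schwarzschild cone. Its mass is $m_B$ by Lemma~\ref{lem:schw}.
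\end{proof}

\section{The Gibbons--Penrose inequality and proof of Theorem~\ref{thm:GP}}

\begin{proof}[Proof of Theorem~\ref{thm:GP}]
By Lemma~\ref{lem:schw}, the cone is asymptotically flat with $E=m$. We shift the parameter so that $\Si_0=\{s=0\}$ and apply Lemma~\ref{lem:shift} with $c=H$. This gives admissible data $(g,\zeta,\tilde\theta)$ for which $8\pi\tilde E$ is the left hand side of \eqref{GP}. Hence \eqref{GP} follows from Proposition~\ref{prop:ineq}. A sphere of symmetry has $H=r^{-1}(1-2m/r)$ and attains equality.

Suppose that equality holds. Then $(g,\zeta,\tilde\theta)$ is critical, and Section~\ref{sec:crit} provides a vacuum metric \eqref{hatg} with coefficients $(\tilde\alpha,\tilde Y)$ which induces these data. The Killing field $\partial_U$ of the given spacetime provides a second vacuum metric of this form, with coefficients $(\alpha,Y)$. We have $(Y-\tilde Y)'=0$, and both fields tend to zero by Lemma~\ref{lem:schw} and \eqref{decay}. Hence $Y=\tilde Y$. In particular $Y=0$ on $\Si_0$, so $\partial_U$ is normal to $\Si_0$, and
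\[
H=\alpha\bt=\tfrac12\Big(1-\frac{2m}r\Big)\bt>0\qquad\text{on }\Si_0.
\]

By \eqref{ind}, the function $\phi=(\alpha-\tilde\alpha)\bt$ equals $\theta-\tilde\theta=H\,d\mu_{\Si_0}/d\mu$. It is positive and satisfies $\cD\phi=0$. We subtract the identities \eqref{GT} for the two vacuum metrics and take the trace-free part. This gives
\[
0=\cD\big((\alpha-\tilde\alpha)\mathring B\big)=\phi\,\big(\bt^{-1}\mathring B\big)'.
\]
Since $\bt^{-1}\mathring B\to0$ at infinity, the cone is shear-free. By the Riccati equation, the tidal operator $-B'-B^2$ along each generator is then a multiple of the identity. In Schwarzschild spacetime its eigenvalues are $\pm3m\ell^2r^{-5}$, where $\ell$ is the angular momentum of the generator. Thus all generators are radial. The surface $\Si_0$ is therefore orthogonal to both $\partial_r$ and $\partial_U$, and so it is a sphere of symmetry.
\end{proof}

\begin{thebibliography}{99}

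\bibitem{Al} Spyros Alexakis, \emph{The Penrose inequality on perturbations of the Schwarzschild exterior}, arXiv:1506.06400.

\bibitem{ACR} Stefanos Aretakis, Stefan Czimek, and Igor Rodnianski, \emph{The characteristic gluing problem for the Einstein vacuum equations: linear and nonlinear analysis}, arXiv:2107.02449.

\bibitem{Ba} Robert Bartnik, \emph{Phase space for the Einstein equations}, Commun. Anal. Geom. \textbf{13} (2005), 845--885.

\bibitem{BS} Robert Beig and Walter Simon, \emph{The stationary gravitational field near spatial infinity}, Gen. Relativ. Gravit. \textbf{12} (1980), 1003--1013.

\bibitem{Be} G\"oran Bergqvist, \emph{On the Penrose inequality and the role of auxiliary spinor fields}, Class. Quantum Grav. \textbf{14} (1997), 2577--2583.

\bibitem{Br} Hubert Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differ. Geom. \textbf{59} (2001), 177--267.

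\bibitem{BR} Hubert Bray and Henri Roesch, \emph{Null geometry and the Penrose conjecture}, arXiv:1708.00941.

\bibitem{BW} Simon Brendle and Mu-Tao Wang, \emph{A Gibbons--Penrose inequality for surfaces in Schwarzschild spacetime}, Commun. Math. Phys. \textbf{330} (2014), 33--43.

\bibitem{BM} Gary Bunting and A.~K.~M. Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativ. Gravit. \textbf{19} (1987), 147--154.

\bibitem{CP} Piotr Chru\'sciel and Tim-Torben Paetz, \emph{KIDs like cones}, Class. Quantum Grav. \textbf{30} (2013), art. 235036.

\bibitem{CH} Justin Corvino and Lan-Hsuan Huang, \emph{Localized deformation for initial data sets with the dominant energy condition}, Calc. Var. Partial Differ. Equ. \textbf{59} (2020), art. 42.

\bibitem{He} Markus Heusler, \emph{Black hole uniqueness theorems}, Cambridge University Press, 1996.

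\bibitem{HH} Sven Hirsch and Lan-Hsuan Huang, \emph{Monotonicity of causal Killing vectors and geometry of ADM mass minimizers}, arXiv:2510.10306.

\bibitem{HL} Lan-Hsuan Huang and Dan Lee, \emph{Bartnik mass minimizing initial data sets and improvability of the dominant energy scalar}, arXiv:2007.00593.

\bibitem{HI} Gerhard Huisken and Tom Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differ. Geom. \textbf{59} (2001), 353--437.

\bibitem{Is} Werner Israel, \emph{Event horizons in static vacuum space-times}, Phys. Rev. \textbf{164} (1967), 1776--1779.

\bibitem{KW} Klaus Kr\"oncke and Markus Wolff, \emph{Foliations of asymptotically Schwarzschildean lightcones by surfaces of constant spacetime mean curvature}, arXiv:2412.17563.

\bibitem{LS} Ben Lambert and Julian Scheuer, \emph{Foliation of null cones by surfaces of constant spacetime mean curvature near MOTS}, arXiv:2603.23083.

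\bibitem{LV} Malcolm Ludvigsen and James Vickers, \emph{An inequality relating total mass and the area of a trapped surface in general relativity}, J. Phys. A \textbf{16} (1983), 3349--3353.

\bibitem{MS1} Marc Mars and Alberto Soria, \emph{The asymptotic behaviour of the Hawking energy along null asymptotically flat hypersurfaces}, Class. Quantum Grav. \textbf{32} (2015), art. 185020.

\bibitem{MS2} \bysame, \emph{On the Penrose inequality along null hypersurfaces}, Class. Quantum Grav. \textbf{33} (2016), art. 115019.

\bibitem{O1} OpenAI, \emph{The spacetime Penrose inequality and enclosing area}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} \bysame, \emph{Equality and rigidity in the spacetime Penrose inequality}, preprint, September 2026, github.com/openai/math.

\bibitem{O3} \bysame, \emph{Area-controlled end replacement and the Bondi Penrose inequality in the CKS class}, preprint, September 2026, github.com/openai/math.

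\bibitem{Pen} Roger Penrose, \emph{Naked singularities}, Ann. New York Acad. Sci. \textbf{224} (1973), 125--134.

\bibitem{Ro} Henri Roesch, \emph{Proof of a null Penrose conjecture using a new quasi-local mass}, arXiv:1609.02875.

\bibitem{RS} Henri Roesch and Julian Scheuer, \emph{Mean curvature flow in null hypersurfaces and the detection of MOTS}, Commun. Math. Phys. \textbf{390} (2022), 1149--1173.

\bibitem{Sa} Johannes Sauter, \emph{Foliations of null hypersurfaces and the Penrose inequality}, Ph.D. thesis, ETH Z\"urich, 2008.

\bibitem{SW} Daniel Sudarsky and Robert Wald, \emph{Extrema of mass, stationarity, and staticity, and solutions to the Einstein--Yang--Mills equations}, Phys. Rev. D \textbf{46} (1992), 1453--1474.

\bibitem{WW} Jingbo Wan and Yipeng Wang, \emph{The Gibbons--Penrose inequality in Minkowski spacetime}, arXiv:2611.08609.

\end{thebibliography}

\end{document}
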